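\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trd}{\operatorname{trd}}
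\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bs}{\backslash}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}
\title[Isospectral quotients]{Isospectral quotients of a product of hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Laplace spectrum on functions of a compact quotient $\Gamma\bs\bbH^n$, with $\Gamma\subset\PSL_2(\R)^n$, determines the spectrum on $p$-forms and on every other homogeneous bundle. For an irreducible lattice it also determines, up to isometries of $\bbH^n$, the non-spherical part of $L^2(\Gamma\bs\PSL_2(\R)^n)$. For congruence lattices it determines the spherical part apart from boundedly many parameters in each unit ball. Such exceptions do occur: we construct isospectral compact Shimura surfaces that are not representation equivalent.
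\end{abstract}

\maketitle

\section*{Introduction}
Let $\Gamma$ and $\Gamma'$ be uniform lattices in the isometry group $\tilde G$ of a symmetric space $X$. There are three natural senses in which the quotients $\Gamma\bs X$ and $\Gamma'\bs X$ may have the same spectrum.
\begin{enumerate}
\item[(I)] They are \emph{isospectral}: the Laplacians on functions have the same eigenvalues, counted with multiplicity.
\item[(II)] They are isospectral on every $\tilde G$-homogeneous vector bundle, and in particular on $p$-forms for all $p$.
\item[(III)] They are \emph{representation equivalent}: $L^2(\Gamma\bs\tilde G)\cong L^2(\Gamma'\bs\tilde G)$.
\end{enumerate}
The implications (III)$\Rightarrow$(II)$\Rightarrow$(I) always hold (see \cite{DG}), and they lie behind the constructions of Vign\'eras \cite{Vi} and Sunada \cite{Su}. When $X$ is the hyperbolic plane $\bbH$, the three conditions are equivalent. This goes back to Huber \cite{Hu} for Riemann surfaces, and was extended to orbifolds in \cite{DS,DR}.

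Whether the implications can be reversed for other spaces of noncompact type is a basic inverse spectral problem; see Pesce \cite{Pe} and Rajan \cite{Ra2}. Outside this class (I) does not imply (II), as shown by the nilmanifolds of Gordon \cite{Go} and the lens spaces of Ikeda \cite{Ik}. In higher rank the spectrum is known to determine the lengths of the closed geodesics \cite{DKV,PR}. Prasad and Rapinchuk \cite{PR} deduced from this, assuming Schanuel's conjecture, that it often determines the commensurability class. The difficulty in going further is that a conjugacy class has several parameters, and its length records only one combination of them.

In this paper we decide both implications for lattices in $G=\PSL_2(\R)^n$, acting on the product $X=\bbH^n$ of $n$ hyperbolic planes. The first one can be reversed.

\begin{thm}\label{t:bundles}
Let $\Gamma,\Gamma'\subset\PSL_2(\R)^n$ be uniform lattices. If $\Gamma\bs\bbH^n$ and $\Gamma'\bs\bbH^n$ are isospectral, then they are isospectral on every homogeneous vector bundle. In particular, they are isospectral on $p$-forms for all $p$.
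\end{thm}

\begin{rem}
The lattices may be reducible, non-arithmetic, or have torsion. The point of the proof is that the heat trace determines the rotation angles of all conjugacy classes, even when many classes have the same length. For a single nondegenerate closed geodesic of a given length, results of this kind come from wave invariants \cite{Gu}. For cone points on a surface see \cite{DS,DR,Uc}.
\end{rem}

We now turn to (III). Here $\tilde G=\PGL_2(\R)^n\rtimes S_n=G\rtimes W$, where $W=\{\pm1\}^n\rtimes S_n$ permutes the factors and reflects each of them. For an irreducible unitary representation $\pi$ of $G$, let $m_\Gamma(\pi)$ be its multiplicity in $L^2(\Gamma\bs G)$, and put
\[M_\Gamma(\pi)=\sum_{w\in W}m_\Gamma(\pi^w).\]
Since $L^2(\Gamma\bs\tilde G)$ is induced from $L^2(\Gamma\bs G)$, condition (III) says exactly that $M_\Gamma=M_{\Gamma'}$.

A spherical $\pi$ corresponds to a joint eigenfunction of the $n$ partial Laplacians, with eigenvalues $\frac14+r_j^2$, and we write $r_\pi=(r_1,\ldots,r_n)$. It is tempered when $r_\pi\in\R^n$. The other representations correspond to hybrid forms, which are holomorphic or antiholomorphic in at least one variable.

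\begin{thm}\label{t:mult}
Let $n\geq2$, and let $\Gamma,\Gamma'\subset\PSL_2(\R)^n$ be isospectral irreducible uniform lattices.
\begin{enumerate}
\item For every non-spherical $\pi$ we have $M_\Gamma(\pi)=M_{\Gamma'}(\pi)$.
\item If $\Gamma$ and $\Gamma'$ are congruence lattices, the same holds for every non-tempered $\pi$, and there is a constant $C$ such that for all $a\in\R^n$
\[\sum_{\substack{\pi\ \mathrm{spherical}\\ |r_\pi-a|\leq1}}|M_\Gamma(\pi)-M_{\Gamma'}(\pi)|\leq C.\]
\end{enumerate}
\end{thm}

\begin{rem}
The number of spherical parameters with $|r_\pi|\leq T$ is of order $T^{2n}$, and by (2) the two joint spectra differ in only $O(T^n)$ of them. According to Serre's conjecture, the congruence assumption always holds. No transcendence hypothesis is needed.
\end{rem}

The exceptions in (2) come from finitely many quadratic extensions of the field of definition. For many of the standard lattices there are no such extensions.

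\begin{cor}\label{c:equiv}
Let $\Gamma,\Gamma'$ be as in Theorem \ref{t:mult}. Suppose that each is a group $\Gamma_0(\fn)$, $\Gamma_1(\fn)$ or $\Gamma(\fn)$ in the norm one units of a maximal order, over a field of odd narrow class number. Then $\Gamma$ and $\Gamma'$ are representation equivalent.
\end{cor}

In general the exceptions cannot be removed, and (II) does not imply (III).

\begin{thm}\label{t:example}
There are torsion free, irreducible, uniform congruence lattices $\Gamma_+,\Gamma_-\subset\PSL_2(\R)^2$, defined over $\Q(\sqrt{17})$, which are isospectral on every homogeneous vector bundle but are not representation equivalent. The unordered joint spectra of their two partial Laplacians are different.
\end{thm}

\begin{rem}
Part (1) of Theorem \ref{t:mult} uses the difference of the kernels of two neighboring weights, as in Selberg's hybrid trace formula \cite{Ke1,Ke2}. Part (2) and Theorem \ref{t:example} use the splitting of the trace formula into stable and unstable terms, due to Labesse and Langlands \cite{LL}. The lattices $\Gamma_\pm$ are adelically conjugate, like those in \cite{Vi,Ra1}, and the role of the unstable terms for such pairs is studied in \cite{Ra1,BP}. In our example an unstable term is present, but it cancels on every level set of the length.
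\end{rem}

\section{Notation and preliminaries}
We write $A\lesssim B$ or $A=O(B)$ when $|A|\leq cB$ for a constant $c$, which may depend on the lattices, and $A\asymp B$ when $A\lesssim B\lesssim A$. Our Fourier transform is $\hat h(u)=\frac1{2\pi}\int_\R h(r)e^{-iru}dr$.

\subsection{Weights}\label{s:weights}
Let $k_\theta\in\PSL_2(\R)$ be the rotation of $\bbH$ about $i$ by the angle $\theta$. A vector has weight $m\in\Z$ if $k_\theta$ multiplies it by $e^{im\theta}$. The principal and complementary series contain every weight once. The discrete series $D_{\pm k}$, $k\geq1$, contain the weights $\pm k,\pm(k+1),\ldots$, and the trivial representation contains only the weight $0$. In each of them the Laplacian (minus the Casimir operator) acts by a scalar $\frac14+r^2$, with $r=i(k-\frac12)$ for $D_{\pm k}$.

For $m\in\Z^n$ let $L^2(\Gamma\bs G,m)$ be the subspace of weight $m$. A homogeneous bundle is given by a finite dimensional unitary representation $\tau$ of the stabilizer $\mathrm O(2)^n\rtimes S_n$ of a point. Its sections form the sum of the spaces $L^2(\Gamma\bs G,m)$ over the weights of $\tau$, and its Laplacian is the sum of the Laplacians of the $n$ factors. By Kuga's lemma this is the Hodge Laplacian in the case of $p$-forms. The multiset of weights of $\tau$ is invariant under $W$.

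\subsection{Conjugacy classes}
An element of $\PSL_2(\R)$ is hyperbolic of length $\ell>0$ if its squared trace is $4\cosh^2(\ell/2)$. We say that it has angle $\theta\in[0,\pi]$ if it is conjugate to $k_{\pm\theta}$, so the identity has angle $0$.

Elements of a uniform lattice have no parabolic components. The $\tilde G$-conjugacy class $c$ of such an element is therefore described by a multiset of lengths $\ell_1,\ldots,\ell_k$ and a multiset $\Theta(c)$ of $n-k$ angles. We put
\[L(c)=(\ell_1^2+\cdots+\ell_k^2)^{1/2},\qquad D(c)=\prod_{j=1}^k2\sinh(\ell_j/2).\]
We call $c$ totally hyperbolic if $k=n$, and elliptic-hyperbolic if $k=1$ and no angle is $0$. Denoting centralizers by a subscript, let
\[v_\Gamma(c)=\sum_{\{\gamma\}\subset c}\vol(\Gamma_\gamma\bs G_\gamma),\]
where the sum is over the $\Gamma$-conjugacy classes contained in $c$. Only finitely many $\Gamma$-conjugacy classes have $L$ below a given bound.

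\subsection{The trace formula}
Let $h$ be an even entire function. We assume either that $\hat h\in C_c^\infty(\R)$, or that $h$ is a finite combination of Gaussians $e^{-Tr^2+br}$ with $T>0$ and $b\in\C$. For each $m\in\Z$ there is a function $f_{m,h}$ on $\PSL_2(\R)$ which acts in an irreducible representation as $h(r)$ times the projection to the weight $m$. Let $I_m(\gamma;h)$ be its orbital integral at $\gamma$. With the usual Haar measures these integrals are as follows; see \cite{He}, and also \cite[Lemma 2.1]{Ke2}.

\begin{lem}\label{l:orbital}
If $\gamma$ is hyperbolic of length $\ell$, then for every $m$
\[I_m(\gamma;h)=\frac{\hat h(\ell)}{2\sinh(\ell/2)}.\]
In weight zero, $I_0(1;h)=\frac1{4\pi}\int_\R h(r)r\tanh(\pi r)dr$, and for $0<\theta\leq\pi$
\[I_0(k_{\pm\theta};h)=\frac1{4\sin(\theta/2)}\int_\R h(r)\frac{\cosh((\pi-\theta)r)}{\cosh(\pi r)}dr.\]
\end{lem}

For a function $f$ on $G$ and $\gamma\in c$, let $O_c(f)$ be the sum of the orbital integrals of $f$ at the elements $w(\gamma)$, $w\in W$. Summing Selberg's trace formula over $W$ gives
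\begin{equation}\label{e:trace}
\sum_\pi M_\Gamma(\pi)\tr\pi(f)=\sum_c v_\Gamma(c)O_c(f).
\end{equation}
This holds for $f\in C_c^\infty(G)$ and for products of the functions $f_{m,h}$.

\subsection{Arithmetic lattices}\label{s:arith}
Let $n\geq2$ and let $\Gamma$ be irreducible and uniform. By \cite[Chapter IX]{Ma} and \cite{Bo}, there is a quaternion division algebra $B$ over a totally real field $F$, split at a set $S=\{\sigma_1,\ldots,\sigma_n\}$ of real places and ramified at the other real places, with the following properties. The lattice $\Gamma$ lies in the image of the elements of $B^\times$ of totally positive norm, and it is commensurable with the image of the norm one group $\calO^1$ of a maximal order $\calO$. It is a congruence lattice if it contains the image of a principal congruence subgroup of $\calO^1$. We refer to \cite{Vi2} for the standard facts on quaternion algebras.

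If $\gamma\in\Gamma$ is the image of $b\in B^\times$, we put
\[x(\gamma)=\trd(b)^2/\nrd(b)\in F.\]
Then $\sigma_j(x(\gamma))$ is the squared trace of $\gamma_j$, while $0\leq\sigma(x(\gamma))\leq4$ for the real places $\sigma\notin S$. In particular, $\gamma\neq1$ has no trivial component.

\section{The heat trace}
For $h(r)=e^{-tr^2}$ we have $\hat h(u)=(4\pi t)^{-1/2}e^{-u^2/4t}$. With this choice let $E_\theta(t)=I_0(k_\theta;h)$ for $\theta\in[0,\pi]$, and let $E_\Theta=\prod_{\theta\in\Theta}E_\theta$ for a multiset $\Theta$. We group the classes according to their length and angles by setting
\[a_\Gamma(L,\Theta)=\sum_{L(c)=L,\ \Theta(c)=\Theta}\frac{v_\Gamma(c)}{D(c)}.\]
In weight zero the trace formula then reads
\begin{equation}\label{e:heat}
e^{nt/4}\sum_\lambda e^{-t\lambda}=\sum_{L,\Theta}a_\Gamma(L,\Theta)\,(4\pi t)^{(|\Theta|-n)/2}E_\Theta(t)\,e^{-L^2/4t},
\end{equation}
where $\lambda$ runs over the Laplace eigenvalues of $\Gamma\bs\bbH^n$. We will show that all the coefficients can be recovered from the left hand side.

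\subsection{Algebraic independence}
For $\theta>0$, expanding $e^{-tr^2}$ under the integral gives an asymptotic series $\hat E_\theta=\sum_{N\geq0}e_N(\theta)t^N$ for $E_\theta$ as $t\to0$. The function $\cosh((\pi-\theta)r)/\cosh(\pi r)$ is positive and $\asymp e^{-\theta|r|}$. Hence, for fixed $\theta$,
\begin{equation}\label{e:growth1}
|e_N(\theta)|\asymp\frac{(2N)!}{N!\,\theta^{2N}}\asymp\Gamma(N+\tfrac12)\Big(\frac4{\theta^2}\Big)^N.
\end{equation}
For $\theta=0$ we have
\[E_0(t)=\frac1{4\pi t}-\frac1\pi\int_0^\infty\frac{re^{-tr^2}}{e^{2\pi r}+1}dr.\]
We let $\hat E_0$ be the asymptotic series of $E_0(t)-\frac1{4\pi t}$, and find in the same way that
\begin{equation}\label{e:growth2}
|e_N(0)|\asymp\Gamma(N+\tfrac32)\pi^{-2N}.
\end{equation}
All of these series diverge, and different angles in $[0,\pi]$ give different exponential rates in \eqref{e:growth1} and \eqref{e:growth2}. To exploit this we use the asymptotic calculus of divergent series of Bender \cite{Be}, in the form given by Borinsky \cite{Bor}.

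\begin{lem}\label{l:indep}
The formal power series $\hat E_\theta$, $\theta\in[0,\pi]$, are algebraically independent over $\C(t)$.
\end{lem}
\begin{proof}
Suppose that $P(\hat E_{\theta_1},\ldots,\hat E_{\theta_s})=0$, where the angles are distinct and $P\in\C[t][X_1,\ldots,X_s]$ is nonzero and of minimal degree in the $X_i$. We may assume that every variable occurs, and that $\theta_1$ has the largest exponential rate. Write $e_N=e_N(\theta_1)$ and $b_N=|e_N|$, so that $b_{N-1}\asymp b_N/N$.

The Gamma function is logarithmically convex. So for fixed $J\geq0$, each product $b_jb_{N-j}$ with $J<j<N-J$ is $O(b_{N-J-1})$, and therefore
\begin{equation}\label{e:middle}
\sum_{j=J}^{N-J}b_jb_{N-j}=O(b_{N-J}).
\end{equation}
Let $\calR$ be the set of series $A=\sum A_Nt^N$ for which there is a series $\partial A=\sum d_jt^j$ such that, for every fixed $J\geq0$,
\[A_N=\sum_{j<J}d_je_{N-j}+O(b_{N-J})\qquad(N\to\infty).\]
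The series $\partial A$ is unique, because $b_{N-1}/b_N\to0$. For $A,B\in\calR$, \eqref{e:middle} gives
\[(AB)_N=\sum_{j<J}(A_jB_{N-j}+B_jA_{N-j})+O(b_{N-J}).\]
Inserting the expansions of $A_{N-j}$ and $B_{N-j}$ to order $J-j$, we see that $AB\in\calR$ and $\partial(AB)=A\,\partial B+B\,\partial A$. So $\calR$ is a ring and $\partial$ is a derivation.

Clearly $\partial\hat E_{\theta_1}=1$, and $\partial$ kills the polynomials in $t$. It also kills $\hat E_{\theta_i}$ for $i>1$, since the coefficients of these series are exponentially smaller than $b_N$. Applying $\partial$ to our relation shows that $\partial P/\partial X_1$ is again a relation. It is nonzero and of smaller degree, which is a contradiction.
\end{proof}

\subsection{Recovering the angles}
\begin{prop}\label{p:angles}
If $\Gamma,\Gamma'\subset G$ are isospectral uniform lattices, then $a_\Gamma(L,\Theta)=a_{\Gamma'}(L,\Theta)$ for all $L$ and $\Theta$.
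\end{prop}
\begin{proof}
Suppose not. Let $L_0$ be the smallest length at which some coefficients differ, and let $L_1>L_0$ be the next length that occurs in either lattice.

We first bound the tail of \eqref{e:heat}. Since
\[\frac1{\cosh(\pi r)}\leq\frac{\cosh((\pi-\theta)r)}{\cosh(\pi r)}\leq1,\]
we have $E_\theta(t)\lesssim t^{-1}E_\theta(1)$ uniformly for $0<t\leq1$ and $\theta\in[0,\pi]$. All the terms in \eqref{e:heat} are nonnegative. Comparing them with their values at $t=1$, we see that those with $L\geq L_1$ contribute $O(t^{-n}e^{-L_1^2/4t})$.

Now subtract the two heat traces and multiply by $e^{L_0^2/4t}$. This shows that the finite sum
\[\sum_\Theta\big(a_\Gamma(L_0,\Theta)-a_{\Gamma'}(L_0,\Theta)\big)(4\pi t)^{(|\Theta|-n)/2}E_\Theta(t)\]
is exponentially small as $t\to0$, so its asymptotic series vanishes. The terms with $|\Theta|-n$ even involve integral powers of $t$ and the others half-integral powers, so the two groups vanish separately. Distinct multisets give distinct monomials $E_\Theta$. Hence one of the two groups gives a nontrivial polynomial relation over $\C(t)$ among the $\hat E_\theta$, contrary to Lemma \ref{l:indep}.
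\end{proof}

\subsection{Proof of Theorem \ref{t:bundles}}
Fix $m\in\Z^n$ and apply \eqref{e:trace} to $f=\prod_jf_{m_j,h}$ with $h(r)=e^{-tr^2}$. The spectral side is $e^{nt/4}$ times the heat trace on $\bigoplus_{w\in W}L^2(\Gamma\bs G,wm)$. On the geometric side, if $\gamma\in c$ and $\gamma_j^*$ denotes the reflection of $\gamma_j$, then
\[O_c(f)=\sum_{s\in S_n}\prod_{j=1}^n\big(I_{m_{s(j)}}(\gamma_j;h)+I_{m_{s(j)}}(\gamma_j^*;h)\big).\]
By Lemma \ref{l:orbital}, the $k$ hyperbolic components contribute the factor
\[2^k(4\pi t)^{-k/2}e^{-L(c)^2/4t}/D(c)\]
to each summand. The contribution of any other component depends only on its angle and on the weight assigned to it. So $D(c)O_c(f)$ depends on $c$ only through $L(c)$ and $\Theta(c)$.

By Proposition \ref{p:angles}, the geometric sides for $\Gamma$ and $\Gamma'$ agree for all $t>0$. Hence the spectra on $\bigoplus_wL^2(\Gamma\bs G,wm)$ and $\bigoplus_wL^2(\Gamma'\bs G,wm)$ agree. Summing over the weights $m$ of a homogeneous bundle gives $|W|$ copies of its spectrum, by section \ref{s:weights}. This proves the theorem. \qed

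\section{The hybrid spectrum}
In this section $n\geq2$, and $\Gamma,\Gamma'$ are isospectral irreducible uniform lattices, with fields and split places $(F,S)$ and $(F',S')$.

\subsection{Classes with an elliptic component}
In an irreducible lattice the components of an element are Galois conjugate, so one angle already determines all the lengths.

\begin{prop}\label{p:mixed}
There is an isomorphism $F\cong F'$ carrying $S$ to $S'$. Moreover, $v_\Gamma(c)=v_{\Gamma'}(c)$ for every class $c$ that is not totally hyperbolic.
\end{prop}
\begin{proof}
Choose a quadratic extension $E/F$ that is split at $\sigma_1$, complex at all other real places, and non-split at the finite places where $B$ ramifies. Then $E$ embeds in $B$, and its units of relative norm one have rank one. A suitable power of such a unit gives an elliptic-hyperbolic element $\gamma\in\Gamma$. Exactly one real embedding of $x(\gamma)$ is greater than $4$, so $F=\Q(x(\gamma))$.

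By Proposition \ref{p:angles}, there is $\gamma'\in\Gamma'$ with the same length and angles. Then also $F'=\Q(x(\gamma'))$, and the sets $\{\sigma(x(\gamma))\}_{\sigma\in S}$ and $\{\sigma(x(\gamma'))\}_{\sigma\in S'}$ coincide. So $x(\gamma)\mapsto x(\gamma')$ defines the required isomorphism.

Now let $\gamma$ be any element of $\Gamma$ or $\Gamma'$ having a component of angle $\theta$, and put $y=4\cos^2(\theta/2)$. As $\sigma$ runs over all real places, $\sigma(x(\gamma))$ runs over the Galois conjugates of $y$, each taken $[F:\Q]/[\Q(y):\Q]$ times. The values greater than $4$ are exactly the numbers $4\cosh^2(\ell_j/2)$.

Thus for $\Theta\neq\emptyset$, at most one class $c$ with $\Theta(c)=\Theta$ meets $\Gamma\cup\Gamma'$. For this class $v_\Gamma(c)=D(c)\,a_\Gamma(L(c),\Theta)$, and likewise for $\Gamma'$. The result follows from Proposition \ref{p:angles}.
\end{proof}

\subsection{Proof of Theorem \ref{t:mult} (1)}
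Fix $k\geq1$, choose $h$ with $\hat h\in C_c^\infty(\R)$ and $h(i(k-\frac12))=1$, and let
\[f_1=f_{k,h}-f_{k-1,h}.\]
The trace of $f_1$ is $1$ in $D_k$. It vanishes in every other nontrivial irreducible representation, since such a representation contains either both or neither of the weights $k$ and $k-1$. By Lemma \ref{l:orbital}, the hyperbolic orbital integrals of $f_1$ vanish.

Apply \eqref{e:trace} to $f_1\otimes f'$ with $f'\in C_c^\infty(\PSL_2(\R)^{n-1})$. The totally hyperbolic classes do not contribute, so by Proposition \ref{p:mixed} the geometric sides for $\Gamma$ and $\Gamma'$ agree. As the lattices are irreducible, the only representation that occurs with a trivial component is the trivial one, and it occurs once for each lattice. Consequently
\[\sum_{\pi'}\big(M_\Gamma(D_k\otimes\pi')-M_{\Gamma'}(D_k\otimes\pi')\big)\tr\pi'(f')=0\]
for all $f'$. By the linear independence of characters, every coefficient is zero. Each non-spherical representation is $W$-conjugate to some $D_k\otimes\pi'$, so we are done. \qed

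\section{The spherical spectrum}
It remains to compare the totally hyperbolic classes. For congruence lattices we do this by approximating them, at the finite places, by elliptic-hyperbolic classes.

\subsection{Stable and unstable terms}\label{s:stable}
Let $\Gamma$ be a congruence lattice as in section \ref{s:arith}. For $x\in F\setminus\{0,4\}$ put
\[v_\Gamma(x)=\sum_{\{\gamma\}:\,x(\gamma)=x}\vol(\Gamma_\gamma\bs G_\gamma).\]
The norms of the lifts of elements of $\Gamma$ lie in finitely many classes modulo $F^{\times2}$. We fix totally positive representatives $\delta$ for these classes, and we need only consider $x=s^2/\delta$ with $s\in F^\times$. Each $\gamma$ with $x(\gamma)=x$ has a unique lift of trace $s$ and norm $\delta$.

The lifts of norm $\delta$ form finitely many cosets of a principal congruence subgroup. So they are the rational points of a compact open subset $U_\delta$ of the finite adelic elements of norm $\delta$. Choose a finite set $\Sigma$ of finite places, containing those where $B$ ramifies or some $\delta$ is not a unit, such that outside $\Sigma$ the set $U_\delta$ is defined by the conditions $b\in\calO_v$. Choose also a compact open subgroup $V\subset B^\times(\A_f)$, equal to $\calO_v^\times$ outside $\Sigma$, whose conjugation action preserves each $U_\delta$. Let $\Omega$ be the group of characters of the finite group
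\[\A^\times/F^\times F_\infty^+\nrd(V).\]

Let $E=F(\sqrt{s^2-4\delta})$. We assume that $E$ is a field and is complex at the real places outside $S$, since otherwise $v_\Gamma(x)=0$. Let $\omega_E$ be its quadratic character. If $b\in B$ has trace $s$ and norm $\delta$, and $\omega\in\{1,\omega_E\}$, define
\[J^\omega(b)=\int_{\A_{E,f}^\times\bs B^\times(\A_f)}1_{U_\delta}(g^{-1}bg)\,\omega(\nrd g)\,dg.\]
Here the unit groups of the local maximal orders have measure one. If there is no such $b$, we put $J^\omega=0$.

\begin{lem}\label{l:stable}
We have $v_\Gamma(x)=v_\Gamma^{\mathrm{st}}(x)+v_\Gamma^{\mathrm{un}}(x)$, where
\[v_\Gamma^{\mathrm{st}}(x)=c_B\,c_E\vol(\Gamma\bs G)\,J^1(b)\]
and $v^{\mathrm{un}}_\Gamma(x)=0$ unless $\omega_E\in\Omega$. If $\omega_E\in\Omega$ and $E$ is split at all places of $S$, then
\[v_\Gamma^{\mathrm{un}}(x)=c_B\,c_E\vol(\Gamma\bs G)\,J^{\omega_E}(b).\]
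The constant $c_B>0$ depends only on $B$, and $c_E>0$ only on $E/F$ and $S$.
\end{lem}
\begin{proof}
Choose $f\in C_c(G)$, invariant under conjugation by $\mathrm O(2)^n$, whose orbital integral is $1$ at the elements with squared traces $\sigma_j(x)$. On the compact space $Y=B^\times F_\infty^\times\bs B^\times(\A)$ consider the function
\[k(g)=\sum_{\trd b=s,\ \nrd b=\delta}1_{U_\delta}(g_f^{-1}bg_f)\,f(g_S^{-1}bg_S).\]
Let $Y^0\subset Y$ be the image of $B^\times(F_\infty)^0\times V$. On $Y^0$ we have $k(g)=\sum_{x(\gamma)=x}f(g_S^{-1}\gamma g_S)$. Modulo compact groups, $Y^0$ is the quotient of $G$ by a lattice commensurable with $\Gamma$. So the mean value of $k$ on $Y^0$ is $v_\Gamma(x)/\vol(\Gamma\bs G)$.

By strong approximation, $Y^0$ is the fiber over $1$ of the surjection $\nrd:Y\to\A^\times/F^\times F_\infty^+\nrd(V)$. Hence this mean value equals
\[\sum_{\omega\in\Omega}\int_Yk(g)\,\omega(\nrd g)\,dg,\]
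where $dg$ is the invariant probability measure. The elements $b$ in the sum defining $k$ form at most one $B^\times$-conjugacy class, with centralizer $E^\times$. Unfolding, the term of $\omega$ is therefore a constant depending on $B$, times
\[\int_{E^\times F_\infty^\times\bs\A_E^\times}\omega(N_{E/F}z)\,dz,\]
times an integral over $\A_E^\times\bs B^\times(\A)$. By class field theory, the displayed integral vanishes unless $\omega\in\{1,\omega_E\}$, and it has the same value in these two cases.

The finite part of the remaining integral is $J^\omega(b)$. For $\omega=1$ its archimedean part is a positive constant, which depends only on $S$ and the signature of $E$. If $E$ is split at all places of $S$, then $\omega_E\circ\nrd$ is trivial on $B^\times(F_\infty)$, so $\omega_E$ gives the same constant.
\end{proof}

The unstable integral is explicit at a place $v\notin\Sigma$ that is unramified in $E$. Let $q$ be the size of the residue field and $\varpi$ a uniformizer. Suppose that $s$ is integral at $v$, and write $|s^2-4\delta|_v=q^{-2M}$. In the tree of $\PGL_2(F_v)$, the element $b$ fixes the vertices within distance $M$ of an apartment if $v$ splits, or of a vertex if $v$ is inert. The local factor of $J^{\omega_E}(b)$ counts these vertices, modulo translations in the first case and with alternating signs in the second. It is thus $1+\sum_{j=1}^M(q-1)q^{j-1}$ or $1+\sum_{j=1}^M(-1)^j(q+1)q^{j-1}$. In both cases
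\begin{equation}\label{e:fundamental}
J_v^{\omega_E}(b)=\big(\omega_{E,v}(\varpi)\,q\big)^M.
\end{equation}

\subsection{Stable contribution}
Now let $\Gamma,\Gamma'$ be isospectral congruence lattices. We identify $(F,S)$ with $(F',S')$ by Proposition \ref{p:mixed}. Let $\Aut(F,S)$ be the group of automorphisms of $F$ that preserve $S$, and put
\[d(x)=\sum_{\alpha\in\Aut(F,S)}\big(v_\Gamma(\alpha x)-v_{\Gamma'}(\alpha x)\big).\]
Let $c(x)$ denote the class with squared traces $\sigma_j(x)$. The set of $x$ with $c(x)=c$ is stable under $\Aut(F,S)$, so for a class $c$ of positive length
\begin{equation}\label{e:classes}
v_\Gamma(c)-v_{\Gamma'}(c)=\frac1{|\Aut(F,S)|}\sum_{c(x)=c}d(x).
\end{equation}
Suppose that $\sigma_1(x)>4$ and $0<\sigma(x)<4$ at all other real places. Then $x$ generates $F$, and the elements with class $c(x)$ form a single orbit of $\Aut(F,S)$. Proposition \ref{p:mixed} therefore shows that $d(x)=0$ for such $x$.

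Twisting the $F$-structure of $B$ by $\alpha$, we can view $x\mapsto v_\Gamma(\alpha x)$ as the function attached to another congruence lattice over $(F,S)$. So Lemma \ref{l:stable} applies to every term of $d$, and we may use one set $\Sigma$ and one set of representatives $\delta$ for all of them. Write $d=d^{\mathrm{st}}+d^{\mathrm{un}}$ accordingly. Let $\mathcal E$ be the finite set of quadratic extensions whose character lies in one of the groups $\Omega$. These extensions are unramified at the finite places outside $\Sigma$.

\begin{lem}\label{l:vanish}
The function $d^{\mathrm{st}}$ vanishes identically.
\end{lem}
\begin{proof}
Fix $\delta$. The constant $c_E$ and the local factors of $J^1$ outside $\Sigma$ are the same for all the terms. Hence
\[d^{\mathrm{st}}(s^2/\delta)=\kappa(s)\Psi(s),\]
where $\kappa(s)>0$ if $s$ is integral outside $\Sigma$, and $\kappa(s)=0$ otherwise. The factor $\Psi$ is a fixed linear combination of orbital integrals at the places of $\Sigma$. It is a locally constant function on the set of $s\in\prod_{v\in\Sigma}F_v$ with all $s_v^2\neq4\delta$.

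Let $s_0\in F$ with $s_0^2\neq4\delta$. Pick an odd prime $\fp\notin\Sigma$ modulo which $\delta$ is a square. By strong approximation in $F$ away from $\sigma_1$, there are infinitely many $s\in F$ satisfying the following conditions:
\begin{itemize}
\item $s$ is integral outside $\Sigma$, and $s^2-4\delta$ has valuation one at $\fp$;
\item $s$ lies in a given compact neighborhood of $s_0$ at the places of $\Sigma$, on which $\Psi$ is constant;
\item $0<\sigma(s^2/\delta)<4$ for all real $\sigma\neq\sigma_1$.
\end{itemize}
Since $F$ is discrete in $\A$, one of them has $\sigma_1(s^2/\delta)>4$, and then $d(s^2/\delta)=0$. The corresponding field is ramified at $\fp$, so it is not in $\mathcal E$, and $d^{\mathrm{un}}(s^2/\delta)=0$. As $\kappa(s)>0$, we conclude that $\Psi(s_0)=\Psi(s)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:equiv}]
For these lattices we can take $\delta=1$, and take for $V$ the unit group of an adelic Eichler order. Then $\Omega$ is the dual of the narrow class group, so $\mathcal E$ is empty and $d=0$. By \eqref{e:classes} and Proposition \ref{p:mixed}, $v_\Gamma(c)=v_{\Gamma'}(c)$ for all $c$. Now \eqref{e:trace} gives $M_\Gamma=M_{\Gamma'}$.
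\end{proof}

\subsection{Unstable contribution}
For a totally hyperbolic class $c$, let $\ell(c)\in\R^n$ be the vector of its lengths in some order. Define a signed measure on $\R^n$ by
\[\nu=\sum_{c\ \mathrm{tot.\ hyp.}}\frac{v_\Gamma(c)-v_{\Gamma'}(c)}{D(c)}\sum_{w\in W}\delta_{w\ell(c)},\]
where $\delta_u$ is the point mass at $u$.

\begin{lem}\label{l:bounded}
The total variation of $\nu$ on a unit ball is bounded independently of the ball.
\end{lem}
\begin{proof}
By Lemma \ref{l:vanish}, only those $x$ with $E\in\mathcal E$ contribute to \eqref{e:classes}. Fix $E$ and $\delta$. At the places of $\Sigma$ we bound the twisted integral by the untwisted one. By Harish-Chandra's bound for orbital integrals \cite{HC}, this is $O(\prod_{v\in\Sigma}|s^2-4\delta|_v^{-1/2})$. At the other places we use \eqref{e:fundamental}. The product formula gives
\[|J^{\omega_E}(b)|\lesssim\prod_{\sigma\mid\infty}|\sigma(s^2-4\delta)|^{1/2}\lesssim\prod_{\sigma\in S}|\sigma(x)-4|^{1/2}=D(c(x)).\]
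Hence $d(x)\lesssim D(c(x))$.

It remains to count the $x$ that occur. If $b\in E$ lifts an element of one of the lattices, then $u=b/\bar b$ is a unit of relative norm one, because a power of that element comes from $\calO^1$. Moreover $x=u+u^{-1}+2$, and the lengths of $c(x)$ are the numbers $|\log|u||$ at the places over $S$. At the other archimedean places $|u|=1$. By Dirichlet's unit theorem, the vectors of logarithms lie in a lattice in $\R^n$, and each comes from boundedly many units. So boundedly many $x$ contribute to any unit ball.
\end{proof}

\subsection{Proof of Theorem \ref{t:mult} (2)}
Define an integer valued function on $\C^n$ by
\[\mu(r)=\sum_{\pi\ \mathrm{spherical}}\big(M_\Gamma(\pi)-M_{\Gamma'}(\pi)\big)\,\#\{\epsilon\in\{\pm1\}^n:\epsilon r_\pi=r\}.\]
Its support is discrete and has bounded imaginary parts. Let $h(r)=\prod_jh_j(r_j)$, where each $h_j$ is a Gaussian or has Fourier transform in $C_c^\infty(\R)$, but need not be even. Apply \eqref{e:trace} in weight zero to the even parts of the $h_j$, and subtract the formulas for the two lattices. By Proposition \ref{p:mixed}, only the totally hyperbolic classes remain, and we get
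\begin{equation}\label{e:poisson}
\sum_r\mu(r)h(r)=2^n\int\hat h\,d\nu.
\end{equation}
For $a,y\in\R^n$ and $T\geq1$, take $h(r)=e^{-Tq_a(r)+ir\cdot y}$ with $q_a(r)=\sum_j(r_j-a_j)^2$. Then $|\hat h(u)|=(4\pi T)^{-n/2}e^{-|u-y|^2/4T}$. By Lemma \ref{l:bounded}, uniformly in $a$, $y$ and $T$,
\begin{equation}\label{e:gauss}
\sum_r\mu(r)e^{-Tq_a(r)+ir\cdot y}=O(1).
\end{equation}

Suppose that $\mu(r_0)\neq0$ for some $r_0\notin\R^n$. For $a$ near $\Re r_0$ we have $\Re q_a(r_0)<0$. For $r\neq r'$ the difference $q_a(r)-q_a(r')$ is a nonconstant affine function of $a$, so we can also choose $a$ such that $q_a$ is injective on the support of $\mu$. Take $y=0$ and let $T\to\infty$. The terms with $\Re q_a(r)\geq0$ have a bounded sum. The other terms form a nonempty finite sum of growing exponentials with distinct exponents, which is unbounded. This contradicts \eqref{e:gauss}, so $\mu$ is supported in $\R^n$.

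Finally, take $T=1$ and compute the mean square of \eqref{e:gauss} over $y\in\R^n$. This gives
\[\sum_r\mu(r)^2e^{-2|r-a|^2}=O(1).\]
Since $\mu$ is integer valued, $|\mu(r)|\leq\mu(r)^2$, and the theorem follows. \qed

\section{Isospectral Shimura surfaces}
In this section we prove Theorem \ref{t:example}. We will arrange that the only unstable term comes from a field whose unit lattice is square. That term will be odd under a reflection of the lattice which is not in $W$.

\subsection{The field}
Let $F=\Q(\sqrt{17})$. It has class number one, and $4+\sqrt{17}$ is a unit of norm $-1$. Let $E$ be the quartic subfield of $\Q(\zeta_{17})$. It is totally real and cyclic over $\Q$, and $E/F$ is ramified only at $\fl=(\sqrt{17})$. Let $\fL$ be the prime of $E$ above $\fl$, let $\tau$ generate $\mathrm{Gal}(E/\Q)$, and write $\bar z=\tau^2z$. The character $\omega=\omega_E$ is trivial at the real places, and on the units at $\fl$ it is the Legendre symbol.

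A unit of relative norm one is congruent to $\pm1$ modulo $\fL$. Let
\[\Lambda=\{\lambda\in\calO_E^\times:\lambda\bar\lambda=1,\ \lambda\equiv1\bmod\fL\}.\]
This is a free abelian group of rank two on which $\tau^2$ acts by inversion. It is thus a free $\Z[i]$-module of rank one. We fix a generator $\lambda_0$ and write
\[\lambda=\lambda_0^a(\tau\lambda_0)^b,\qquad(a,b)\in\Z^2.\]
Fix a real embedding of $E$, and put $\ell(\lambda)=(2\log|\lambda|,2\log|\tau\lambda|)$. Then $\tau$ acts on $\ell(\lambda)$ by a quarter turn, so
\begin{equation}\label{e:square}
|\ell(\lambda)|^2=(a^2+b^2)\,|\ell(\lambda_0)|^2.
\end{equation}

Write $\calO_E=\calO_F[\vartheta]$, and let $y(\lambda)=(\lambda-\bar\lambda)/(\vartheta-\bar\vartheta)\in\calO_F$. This number generates the conductor of the order $\calO_F[\lambda]$.

\begin{lem}\label{l:y}
There is $y_0\in(\Z/17\Z)^\times$ such that $y(\lambda)\equiv y_0a\bmod\fl$ whenever $17\mid b$.
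\end{lem}
\begin{proof}
The identity $y(\lambda\lambda')=\lambda y(\lambda')+\bar\lambda'y(\lambda)$ shows that $y\bmod\fl$ is a homomorphism on $\Lambda$. Its kernel consists of the $\lambda$ with $\lambda\equiv\bar\lambda\bmod\fL^2$, and so is stable under $\tau$. It therefore suffices to find one $\lambda$ outside the kernel.

The field $E$ is generated by a root $z$ of $z^4-z^3-6z^2+z+1$. Here $\bar z=-1/z$, and $u=z-1/z$ satisfies $u^2-u-4=0$. One of $\lambda=\pm z^2$ lies in $\Lambda$, and $(\lambda-\bar\lambda)^2=u^2(u+8)$ has norm $16\cdot68$ over $\Q$. This is divisible by $17$ only once, so $y(\lambda)$ is a unit at $\fl$.
\end{proof}

\begin{lem}\label{l:primes}
There are primes $\fp_1,\fp_2,\fq$ of $F$ with the following properties.
\begin{enumerate}
\item The primes $\fp_1,\fp_2$ are inert in $E$ and have norm $\equiv-1\bmod3$. An element $\lambda\in\Lambda$ is a cube modulo $\fp_1$ if and only if $3\mid a$, and modulo $\fp_2$ if and only if $3\mid b$.
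\item The prime $\fq$ splits in $E$. An element $\lambda\in\Lambda$ is a $17$th power modulo the primes above $\fq$ if and only if $17\mid b$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p\in\{3,17\}$. A $p$th root in $E$ of an element of $\Lambda$ lies in $\Lambda$, and $[E(\zeta_p):E]$ is prime to $p$. By Kummer theory, $L_p=E(\zeta_p,\Lambda^{1/p})$ has Galois group $\Hom(\Lambda,\mu_p)$ over $E(\zeta_p)$. It is also Galois over $F$. Applying Chebotarev's theorem to a homomorphism with kernel $\{17\mid b\}$ gives $\fq$.

For (1), choose $\rho\in\mathrm{Gal}(L_3/F)$ that is nontrivial both on $E$ and on $\zeta_3$. It inverts both $\Lambda$ and $\mu_3$, so it commutes with $\Hom(\Lambda,\mu_3)$. As $\eta$ runs over this group, so does $(\rho\eta)^2=\rho^2\eta^2$. A prime with Frobenius $\rho\eta$ is inert in $E$ and has norm $\equiv-1\bmod3$. Its cubic residue symbol on $\Lambda$ is $(\rho\eta)^2$, which we can therefore prescribe.
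\end{proof}

\subsection{The lattices}
Let $B$ be the quaternion algebra over $F$ ramified exactly at $\fp_1$ and $\fp_2$. Fix an embedding $E\subset B$ and a maximal order $\calO\supset\calO_E$. We impose conditions at four primes.

At $\fp_j$, the residue field of $\calO_{\fp_j}$ is $\calO_E/\fp_j\calO_E$. The group $B_{\fp_j}^1$ maps onto the elements of relative norm one in this field, which form a cyclic group of order $N\fp_j+1$. By Lemma \ref{l:primes}, we obtain homomorphisms $\chi_j:B^1_{\fp_j}\to\Z/3\Z$ with
\[\chi_1(\lambda)=a,\qquad\chi_2(\lambda)=b.\]
A uniformizer of $B_{\fp_j}$ acts on the residue field by conjugation over $\calO_F/\fp_j$. Hence, for $g\in B_{\fp_j}^\times$,
\begin{equation}\label{e:flip}
\chi_j(g^{-1}kg)=\omega_{\fp_j}(\nrd g)\,\chi_j(k).
\end{equation}

At $\fq$, let $K_\fq\subset\SL_2(\calO_{F,\fq})$ consist of the matrices which, modulo $\fq$, are upper triangular with $17$th powers on the diagonal.

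At $\fl$, write $E_\fL=F_\fl(\Pi)$, where $\Pi^2=\varpi$ is a uniformizer of $F_\fl$. Identify $\calO_\fl$ with $M_2(\calO_{F,\fl})$ so that $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$, and let
\[K_\fl=\left\{\begin{pmatrix}k_1&k_2\\ \varpi k_3&k_4\end{pmatrix}\in\SL_2(F_\fl):\ k_i\in\calO_{F,\fl},\ k_1\equiv k_4\equiv1,\ k_2\equiv k_3\bmod\fl\right\}.\]
This is a pro-$17$ group, since $k_2$ and $k_3$ modulo $\fl$ are homomorphisms on the pro-$17$ Iwahori subgroup.

Now define
\[U_\pm=\Big\{k\in\prod_v\calO_v^1:\ k_\fl\in K_\fl,\ k_\fq\in K_\fq,\ \chi_1(k_{\fp_1})\pm\chi_2(k_{\fp_2})=0\Big\},\]
and let $\Gamma_\pm$ be the image of $B^1\cap U_\pm$ in $\PSL_2(\R)^2$. These are irreducible uniform congruence lattices. They are torsion free, because $K_\fl$ is pro-$17$ and $B$ has no element of order $17$. By strong approximation they have the same covolume.

In the notation of section \ref{s:stable} we have $\delta=1$, and we normalize lifts by $s\equiv2\bmod\fl$, so that they lie in $U_\pm$. For $V$ we take the Iwahori subgroup at $\fq$, the product of the central units and the pro-$17$ Iwahori subgroup of $\GL_2$ at $\fl$, and $\calO_v^\times$ elsewhere. Then $\nrd(V)$ has index two in the group of unit ideles. As $F$ has narrow class number one, $\Omega=\{1,\omega\}$.

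By \eqref{e:flip}, $U_-$ is the conjugate of $U_+$ by a uniformizer $g_0$ of $B_{\fp_2}$, and $\omega(\nrd g_0)=-1$. So the stable terms of $\Gamma_+$ and $\Gamma_-$ are equal, and their unstable terms are opposite. Lemma \ref{l:stable} shows that $v_{\Gamma_+}(x)=v_{\Gamma_-}(x)$ unless $x=x_\lambda=(\lambda+\lambda^{-1})^2$ for some $1\neq\lambda\in\Lambda$. In that case the difference is a fixed nonzero multiple of the integral $J^\omega(\lambda)$ attached to $U_+$.

\subsection{Orbital integrals}
Using Legendre symbols, define
\[\phi(a,b)=\begin{cases}\leg{ab}{3}\leg{a}{17}&\text{if }17\mid b,\\ 0&\text{otherwise.}\end{cases}\]

\begin{prop}\label{p:difference}
There is a constant $\kappa\neq0$ such that, for all $1\neq\lambda\in\Lambda$,
\[v_{\Gamma_+}(x_\lambda)-v_{\Gamma_-}(x_\lambda)=\kappa\,\phi(a,b)\,D(c(x_\lambda)).\]
\end{prop}
\begin{proof}
Write $y=y(\lambda)$. We compute the local factors of $J^\omega(\lambda)$, up to nonzero constants that do not depend on $\lambda$.

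At a prime $v\notin\{\fp_1,\fp_2,\fq,\fl\}$ the factor is $\omega_v(y)|y|_v^{-1}$, by \eqref{e:fundamental}.

At $\fp_j$, the compact space $E_{\fp_j}^\times\bs B_{\fp_j}^\times$ is divided into two halves of equal volume by the sign $\epsilon_j=\omega_{\fp_j}(\nrd g)$. By \eqref{e:flip}, the two primes together contribute
\[\sum_{\epsilon_1,\epsilon_2=\pm1}\epsilon_1\epsilon_2\,1_{3\Z}(\epsilon_1a+\epsilon_2b)=-2\leg{ab}{3}.\]
When this is nonzero, $\lambda\not\equiv\pm1$ modulo $\fp_1$ and $\fp_2$, so $y$ is a unit at both primes.

At $\fq$ the character is trivial. A conjugate of $\lambda$ lies in $K_\fq$ exactly when it lies in the Iwahori subgroup and $17\mid b$. Modulo translations, $\lambda$ fixes $2|y|_\fq^{-1}$ oriented edges of the tree. So the factor is $|y|_\fq^{-1}$ if $17\mid b$, and is zero otherwise.

At $\fl$, write $\lambda=u+y'\Pi$, where $u\equiv1\bmod\fl$ and $y'/y$ is a unit. If $k=g^{-1}\lambda g\in K_\fl$, then comparing discriminants gives $k_2k_3\equiv y'^2\bmod\fl$. There are two cases.

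Suppose first that $y\equiv0\bmod\fl$. Then we may replace $K_\fl$ by its subgroup where $k_2\equiv k_3\equiv0$. This subgroup is normalized by $\mathrm{diag}(e,1)$ for every unit $e$. Choosing $e$ with $\omega_\fl(e)=-1$ shows that the integral vanishes.

Suppose next that $y$ is a unit. Then $g^{-1}\lambda g\in K_\fl$ if and only if
\[\Pi':=g^{-1}\Pi g=\begin{pmatrix}p_1&p_2\\ \varpi p_3&p_4\end{pmatrix}\quad\text{with } p_1\equiv p_4\equiv0,\quad p_2\equiv p_3\equiv\pm1\bmod\fl.\]
This is a nonempty open condition on $g$, and it does not involve $\lambda$. The matrix $h$ with columns $\Pi'e_2$ and $e_2$ satisfies $h\Pi h^{-1}=\Pi'$, so $g\in E_\fL^\times h^{-1}$. Its determinant $p_2\equiv\pm1$ is a square modulo $17$, and hence $\omega_\fl(\det g)=1$. So in this case the factor is a positive constant.

Altogether, $J^\omega(\lambda)$ vanishes unless $17\mid b$ and $y$ is a unit at $\fl$. When these conditions hold it is proportional to
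\[\leg{ab}{3}\prod_{v\neq\fl}\omega_v(y)|y|_v^{-1}=\leg{ab}{3}\omega_\fl(y)\,|N_{F/\Q}(y)|,\]
where the product is over finite places and we used the product formulas for $\omega$ and for the absolute value. By Lemma \ref{l:y}, for $17\mid b$ the element $y$ is a unit at $\fl$ exactly when $17\nmid a$, and then $\omega_\fl(y)=\leg{y_0a}{17}$. Finally, $|N_{F/\Q}(y)|$ is proportional to $|\lambda-\lambda^{-1}|\,|\tau\lambda-\tau\lambda^{-1}|=D(c(x_\lambda))$.
\end{proof}

\subsection{Proof of Theorem \ref{t:example}}
Each $x_\lambda$ comes from exactly two elements $\lambda^{\pm1}$. By \eqref{e:heat}, \eqref{e:square} and Proposition \ref{p:difference}, the difference of the heat traces of $\Gamma_+$ and $\Gamma_-$ is a constant multiple of
\[\frac{e^{-t/2}}{t}\sum_{(a,b)\in\Z^2}\phi(a,b)\exp\Big(-\frac{(a^2+b^2)|\ell(\lambda_0)|^2}{4t}\Big).\]
This vanishes, because $\phi(a,-b)=-\phi(a,b)$. So the two surfaces are isospectral, and by Theorem \ref{t:bundles} they are isospectral on every homogeneous bundle.

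Now let $\lambda$ have coordinates $(a,b)=(1,17)$, and let $c=c(x_\lambda)$. The only elements of $F$ with class $c$ are $x_\lambda$ and its conjugate $x_{\tau\lambda}$, and $\tau\lambda$ has coordinates $(-17,1)$. Since $\phi(1,17)=-1$ and $\phi(-17,1)=0$, we get $v_{\Gamma_+}(c)\neq v_{\Gamma_-}(c)$. So the measure $\nu$ of this pair is nonzero. By \eqref{e:poisson}, $M_{\Gamma_+}(\pi)\neq M_{\Gamma_-}(\pi)$ for some spherical $\pi$. Thus the unordered joint spectra differ, and the lattices are not representation equivalent. \qed

\begin{thebibliography}{DKV}

\bibitem[BP]{BP} A. Bartel and A. Page, \emph{Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}, preprint, 2024.

\bibitem[Be]{Be} E. A. Bender, \emph{An asymptotic expansion for the coefficients of some formal power series}, J. London Math. Soc. (2) \textbf{9} (1975), 451--458.

\bibitem[Bo]{Bo} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{8} (1981), 1--33.

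\bibitem[Bor]{Bor} M. Borinsky, \emph{Generating asymptotics for factorially divergent sequences}, Electron. J. Combin. \textbf{25} (2018), Paper 4.1.

\bibitem[DG]{DG} D. DeTurck and C. Gordon, \emph{Isospectral deformations II: trace formulas, metrics, and potentials}, Comm. Pure Appl. Math. \textbf{42} (1989), 1067--1095.

\bibitem[DR]{DR} P. G. Doyle and J. P. Rossetti, \emph{Laplace-isospectral hyperbolic 2-orbifolds are representation-equivalent}, arXiv:1103.4372.

\bibitem[DS]{DS} E. B. Dryden and A. Strohmaier, \emph{Huber's theorem for hyperbolic orbisurfaces}, Canad. Math. Bull. \textbf{52} (2009), 66--71.

\bibitem[DKV]{DKV} J. J. Duistermaat, J. A. C. Kolk and V. S. Varadarajan, \emph{Spectra of compact locally symmetric manifolds of negative curvature}, Invent. Math. \textbf{52} (1979), 27--93.

\bibitem[Go]{Go} C. Gordon, \emph{Riemannian manifolds isospectral on functions but not on 1-forms}, J. Differential Geom. \textbf{24} (1986), 79--96.

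\bibitem[Gu]{Gu} V. Guillemin, \emph{Wave-trace invariants}, Duke Math. J. \textbf{83} (1996), 287--352.

\bibitem[HC]{HC} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, Lecture Notes in Math. 162, Springer, 1970.

\bibitem[He]{He} D. A. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. I}, Lecture Notes in Math. 548, Springer, 1976.

\bibitem[Hu]{Hu} H. Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. \textbf{138} (1959), 1--26.

\bibitem[Ik]{Ik} A. Ikeda, \emph{Riemannian manifolds $p$-isospectral but not $(p+1)$-isospectral}, Geometry of manifolds (Matsumoto, 1988), Academic Press, 1989, 383--417.

\bibitem[Ke1]{Ke1} D. Kelmer, \emph{Distribution of holonomy about closed geodesics in a product of hyperbolic planes}, Amer. J. Math. \textbf{134} (2012), 1613--1653.

\bibitem[Ke2]{Ke2} D. Kelmer, \emph{Hybrid trace formula for a non-uniform irreducible lattice in $\PSL_2(\R)^n$}, preprint, 2012.

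\bibitem[LL]{LL} J.-P. Labesse and R. P. Langlands, \emph{$L$-indistinguishability for $\mathrm{SL}(2)$}, Canad. J. Math. \textbf{31} (1979), 726--785.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Pe]{Pe} H. Pesce, \emph{Vari\'et\'es hyperboliques et elliptiques fortement isospectrales}, J. Funct. Anal. \textbf{134} (1995), 363--391.

\bibitem[PR]{PR} G. Prasad and A. S. Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{109} (2009), 113--184.

\bibitem[Ra1]{Ra1} C. S. Rajan, \emph{On isospectral arithmetical spaces}, Amer. J. Math. \textbf{129} (2007), 791--806.

\bibitem[Ra2]{Ra2} C. S. Rajan, \emph{Some questions on spectrum and arithmetic of locally symmetric spaces}, arXiv:1010.5411.

\bibitem[Su]{Su} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. (2) \textbf{121} (1985), 169--186.

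\bibitem[Uc]{Uc} E. U\c{c}ar, \emph{Spectral invariants for polygons and orbisurfaces}, Ph.D. thesis, Humboldt-Universit\"at zu Berlin, 2017.

\bibitem[Vi]{Vi} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. (2) \textbf{112} (1980), 21--32.

\bibitem[Vi2]{Vi2} M.-F. Vign\'eras, \emph{Arithm\'etique des alg\`ebres de quaternions}, Lecture Notes in Math. 800, Springer, 1980.

\end{thebibliography}
\end{document}
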